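\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\tL}{{\tilde L}}
\newcommand{\tb}{{\tilde b}}
\newcommand{\tD}{{\tilde D}}
\newcommand{\tA}{{\tilde A}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Out}{{\operatorname{Out}}}
\newcommand{\Hom}{{\operatorname{Hom}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\Br}{{\operatorname{Br}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\PGL}{{\operatorname{PGL}}}
\newcommand{\PSL}{{\operatorname{PSL}}}
\newcommand{\PSU}{{\operatorname{PSU}}}
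\newcommand{\Sp}{{\operatorname{Sp}}}
\let\eps=\epsilon
\let\la=\lambda

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Brauer's $k(B)$-conjecture]{Brauer's $k(B)$-conjecture\\ for primes $p\ge7$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for every prime $p\ge7$ a $p$-block of a finite group with defect
group $D$ contains at most $|D|$ irreducible characters, and fewer if $D$ is
non-abelian. The proof combines a bound for class numbers of $p$-constrained
groups with the block theory of finite reductive groups and the blockwise
Alperin weight conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Brauer \cite[Problem~20]{Br} asked whether the number $k(B)$ of irreducible
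characters in a $p$-block $B$ is at most the order of a defect group $D$.
Brauer--Feit \cite{BF} gave a bound quadratic in $|D|$. For $p$-solvable groups
Nagao \cite{Na} reduced the question to the coprime $k(GV)$-problem. This was
solved for large primes by Robinson--Thompson \cite{RT} and, after work of many
authors, in general by Gluck--Magaard--Riese--Schmid \cite{GMRS}. Robinson
\cite{Ro1} then showed that for such groups equality forces $D$ to be abelian.
The inequality is also known for various special defect groups, see \cite{Sa}.
Blocks of finite reductive groups were parametrised by Fong--Srinivasan
\cite{FS}, Cabanes--Enguehard \cite{CE94,CE99} and Kessar--Malle \cite{KM13,KM15},
among others, and Malle \cite{Ma} used this theory to show that for $p\ge5$ no
block of a quasi-simple group is a minimal counterexample. But the conjecture has
resisted reduction to simple groups (see \cite{Mo}), and Robinson \cite{Ro2}
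singles out $p$-constrained groups as an open case.

Here we settle the conjecture, in its strong form, for all primes other than
$2$, $3$ and~$5$.

\begin{thmA}
 Let $p\ge7$ be a prime and $B$ a $p$-block of a finite group with defect group
 $D$. Then $k(B)\le|D|$, and the inequality is strict if $D$ is non-abelian.
\end{thmA}

The proof depends on the classification of finite simple groups. At one point
(Lemma~\ref{lem:awc}) it also uses the blockwise Alperin weight conjecture, which
is proved in the recent preprint \cite{OAI}. Our estimates do not cover the
primes $p\le5$ (see Remark~\ref{rem:small}).

The following special case is established first. It is independent of \cite{OAI}.

\begin{thmB}
 Let $p\ge7$ be a prime and $G$ a finite group with $C_G(O_p(G))\le O_p(G)$.
 Then $G$ has at most $|G|_p$ conjugacy classes, and fewer if its Sylow
 $p$-subgroups are non-abelian.
\end{thmB}

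Theorem~B is a non-coprime version of the $k(GV)$-theorem. Earlier results in this
direction, by Guralnick--Tiep \cite{GT} and Guralnick--Mar\'oti \cite{GuM}, concern
special classes of linear groups. We borrow from them the use of fixed spaces
in the primitive case, and from Keller \cite{Ke} the idea of counting the classes
fixed by an element which permutes a system of imprimitivity. Comparisons with
$p'$-subgroups, as in Lemma~\ref{lem:def}, were studied in \cite{MNR}. The main
difficulty is that the bound is attained, for example by all direct powers of
$C_p\rtimes C_{p-1}$, so an induction cannot afford to lose any constant. We get
around this by comparing an imprimitive group with \emph{one half} of the class
number of the stabiliser of a summand. What is left over comes from pairs of
elements moving almost all summands, and turns out to be small.

For Theorem~A, the weight conjecture lets us discard the components on which the
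bound could be nearly attained. That it gives the case of abelian defect is well
known, see \cite{KLLS}. On every other component we show that the bound holds with
a margin large enough to absorb all automorphisms.

Section~\ref{sec:count} collects estimates for class numbers, and
Section~\ref{sec:constr} contains the proof of Theorem~B. In
Section~\ref{sec:normal} we study the behaviour of blocks under passage to normal
subgroups. Section~\ref{sec:qs} deals with quasi-simple groups (see
Theorem~\ref{thm:qs}); the tightest case is that of blocks of weight~$7$ of linear
and unitary groups. Theorem~A is deduced in Section~\ref{sec:main}.

\section{Counting conjugacy classes}   \label{sec:count}

Throughout the paper $p\ge7$ is a prime and $\tau:=5^{1/3}<1.71$. The number of
conjugacy classes of a finite group $G$ is denoted by $k(G)$.

\subsection{Cosets and commuting pairs}
We use the following results of Gallagher \cite{Ga} freely. If $N\unlhd G$ then
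$k(G)\le k(N)k(G/N)$. At most $k(G_\theta/N)$ irreducible characters of $G$ lie
above $\theta\in\Irr(N)$, with equality if $\theta$ extends to $G_\theta$.
For $H\le G$ we have $|H|k(H)\le|G|k(G)$, that is,
\begin{equation}   \label{eq:sub}
 k(H)^2\le\frac{k(H)}{|H|}\,|G|\,k(G).
\end{equation}
By Garonzi--Mar\'oti \cite{GaM} a permutation group $T$ of degree $n\ge4$ has at
most $5^{(n-1)/3}$ classes. Thus for every degree $n$
\begin{equation}   \label{eq:perm}
 k(T)\le\min\{2^{n-1},\tau^n\}.
\end{equation}

For $N\unlhd G$ and $x\in G$ let $k(xN)$ be the number of $N$-classes in $xN$.
It equals the number of $x$-invariant irreducible characters of $N$. If $x$ and
$y$ commute modulo $N$ we put
$$k_N(x,y):=|N|^{-1}\,|\{(a,b)\in xN\times yN\mid ab=ba\}|.$$

\begin{lem}   \label{lem:coset}
 Let $M\le N$ be normal subgroups of $G$, and let $x,y\in G$ commute modulo $N$.
 \begin{enumerate}[\rm(a)]
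  \item $k_N(y,x)=k_N(x,y)\le k_N(x,1)=k(xN)\le k(N)$.
  \item $k_N(x,y)\le k_{N/M}(xM,yM)\max k_M(x',y')$, where $x'\in xN$ and
   $y'\in yN$ commute modulo $M$. In particular
   $k(xN)\le k(N/M)\max_{x'\in xN}k(x'M)$.
  \item $k(G)=|G:N|^{-1}\sum k_N(x,y)$, summed over the commuting pairs of $G/N$.
  \item If every element of $G$ is conjugate into one of the subgroups
   $G_1,\ldots,G_a$ or one of the cosets $x_1N,\ldots,x_bN$, then
   $k(G)\le\sum_ik(G_i)+\sum_jk(x_jN)$.
 \end{enumerate}
\end{lem}

\begin{proof}
For (a) note that $|C_G(a)\cap yN|$ is $0$ or $|C_N(a)|$. For (b) and (c) sort
commuting pairs by their images modulo $M$, respectively $N$. Part~(d) is clear.
\end{proof}

\subsection{Simple groups}
A simple group is \emph{of characteristic $p$} if it is of Lie type in
characteristic $p$.

\begin{lem}   \label{lem:def}
 Let $S$ be a simple group of characteristic $p$.
 \begin{enumerate}[\rm(a)]
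  \item If $S$ is not of type $A_1$ then $\tau\,k(S)|\Out(S)|<|S|_p$.
  \item If $Y\unlhd X$ and $X/Y$ is almost simple with socle $S$, then there is
   $Y\le X_1<X$ with $\tau\,k(X)/|X|_p<k(X_1)/|X_1|_p$.
 \end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be defined over $\FF_q$, $q=p^f$, and have untwisted rank $r$. For
$\PSL_3(q)$ and $\PSU_3(q)$ we have $|\Out(S)|=2df$ and $k(S)\le(q^2+q+12)/d$ with
$d\in\{1,3\}$, which gives~(a). Otherwise $k(S)\le q^r+68q^{r-1}<11q^r$ by
\cite[Thm.~1.1]{FG}. Now $|S|_p=q^N$, with $N$ the number of positive roots, and
$11\tau|\Out(S)|<q^{N-r}$. The closest cases are $B_2$, where $|\Out(S)|=2f$ and
$N-r=2$, and $A_3$, where $|\Out(S)|\le8f$ and $N-r=3$.

For (b) it suffices to bound $k(X)$ by a sum of fewer than $|S|_p/\tau$ terms
$k(X_j)$, where the $X_j/Y$ are $p'$-subgroups of $X/Y$. If $S\ne\PSL_2(q)$ this
follows from (a) and $k(X)\le k(X/Y)k(Y)$. Let $S=\PSL_2(q)$. The semisimple
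elements of $X/Y\cap\PGL_2(q)$ are conjugate into two tori, and there are at most
two classes of non-trivial unipotent elements. By Shintani descent each of the
$f-1$ non-trivial cosets of $\PGL_2(q)$ in $\Aut(S)$ consists of at most
$2(\sqrt q+2)$ classes under $S$. So by Lemma~\ref{lem:coset}(a),(d) we need at
most $4+2(f-1)(\sqrt q+2)<q/\tau$ terms.
\end{proof}

Let $k^*(S)$ be the largest class number of an almost simple group with socle $S$.
For $g\in\GL(U)$ let $\nu(g)$ be the codimension of its largest eigenspace.

\begin{lem}   \label{lem:cross}
 Let $U$ be an $m$-dimensional space over $\overline\FF_p$ and $L\le\GL(U)$ an
 irreducible quasi-simple group such that $S=L/Z(L)$ is not of characteristic~$p$.
 \begin{enumerate}[\rm(a)]
  \item $k^*(S)\le7^{m-1}$. If $p$ divides $|S|$ then $m\ge4$ and
   $k^*(S)\le\frac92\,7^{m/2}$.
  \item Suppose that $m\ge4$ and that $U$ is not the deleted permutation module of
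   $\fA_c$ with $c\ge16$. Then there is $\nu_0$ with $2\le\nu_0\le m/2$ and
   $k^*(S)\le\frac92\,7^{\nu_0}$, such that the non-scalar $g\in N_{\GL(U)}(L)$
   with $\nu(g)<\nu_0$ induce at most three $S$-classes of automorphisms.
 \end{enumerate}
\end{lem}

\begin{proof}
We first prove (b). The elements with $\nu(g)=1$ are multiples of
pseudo-reflections. If these exist, they generate a primitive group containing
$L$. By the classification of such groups (see \cite[\S1]{KeM}), for $p\ge7$ this
is a symmetric group or the reduction of an exceptional complex reflection group,
and there are at most three classes. So $\nu_0=2$ works whenever $k^*(S)\le220$.
Since $k^*(S)\le k(S)\max\{k(O)\mid O\le\Out(S)\}$, by \cite{Atl} this covers the
sporadic groups, $\fA_c$ for $c\le15$, $\PSL_2(q)$ for $q\le32$, and
\begin{gather*}
 L_3(3),\ L_3(4),\ L_5(2),\ U_3(3),\ U_3(4),\ U_4(2),\ U_4(3),\ U_5(2),\ U_6(2),\
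 S_4(4),\\ S_4(5),\ S_6(2),\ S_6(3),\ O_8^\pm(2),\ G_2(4),\ {}^3D_4(2),\
 {}^2B_2(8),\ {}^2F_4(2)'.
\end{gather*}

Suppose that for every automorphism of prime order some $\alpha$ of its
$S$-conjugates generate a group containing $S$. Intersecting eigenspaces then shows
that $\nu(g)\ge m/\alpha$ for all non-scalar $g$. Let $S$ be one of the remaining
groups of Lie type, of untwisted rank $r$ over $\FF_q$. By \cite[\S\S3--5]{GS} we
may take $\alpha=\max\{6,n+1\}$ if $S$ is classical with natural module of
dimension $n$, and $\alpha=r+4$ otherwise. We have $k^*(S)\le100q^r$ by
\cite[Cor.~1.2]{FG}, and $k^*(\PSL_2(q))\le(q+5)\log_2q$. The Landazuri--Seitz
bounds for $m$ \cite[Table~5.3.A]{KL} now show that $\nu_0=\lceil m/\alpha\rceil$
works. The closest case is $G_2(3)$, with $m\ge14$ and $900<\frac92\,7^3$.

For $\fA_c$ with $c\ge16$ we may take $\alpha=c-1$ by \cite[\S6]{GS}, and
$m\ge c(c-5)/4$ by \cite[Thm.~7]{Ja} and \cite[Prop.~5.3.6]{KL}. Here $k^*(S)$ is
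the number $\pi(c)$ of partitions of $c$, and
$\pi(c)\le231\cdot1.62^{c-16}$ since $\pi(16)=231$, $\pi(17)=297$ and
$\pi(c+1)\le\pi(c)+\pi(c-1)$. So $\nu_0=(c-5)/4$ works.

For $m\ge4$, part~(a) follows from (b), and from \eqref{eq:perm} and $m\ge c-2$ for
the deleted permutation module. If $m\le3$ then either $S=\fA_5$ and $k^*(S)=7$, or
$m=3$, $S\in\{\fA_6,\PSL_2(7)\}$ and $k^*(S)\le28$. In these cases $p\nmid|S|$.
\end{proof}

\subsection{Primitive linear groups}   \label{subsec:prim}
Let $V$ be a finite $\FF_p$-space and $H\le\GL(V)$ irreducible and primitive. We
recall the well-known structure of $H$ (compare \cite{GuM}). Every normal subgroup
acts homogeneously on $V$. A maximal abelian normal subgroup $A$ spans a field
$\FF_q$, $q=p^f$. Put $n=\dim_{\FF_q}V$ and $H_0=C_H(A)$, so that $|H:H_0|\le f$.
Then $F^*(H_0)$ is the central product of $A$ with certain normal subgroups $R$ of
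$H$, which we call the \emph{factors}. Each has a \emph{degree} $m$ and is of one
of two types.
\begin{enumerate}[(i)]
 \item $R=O_r(H_0)$ is non-abelian, $\bar R=R/Z(R)$ is a symplectic $\FF_r$-space of
  dimension $2a$, and $m=r^a$. The group $H_0/C_{H_0}(R)$ is an extension of
  $\bar R$ by a subgroup of $\Sp_{2a}(r)$.
 \item $R$ is the product of an $H$-orbit of $t$ components, with simple quotient
  $S$ and with absolutely irreducible constituents on $V$ of dimension $m_0$. Here
  $m=m_0^t$.
\end{enumerate}
The product of the degrees is at most $n$, and $\bigcap_RC_{H_0}(R)=A$.

\begin{lem}   \label{lem:proj}
 Let $X$ be a subnormal subgroup of $H$ without composition factors of
 characteristic $p$, and let $R$ be a factor of degree $m$.
 \begin{enumerate}[\rm(a)]
  \item If $X\le H_0$ then $k(X/C_X(R))\le7^{m-1}$.
  \item If $X\le C_{H_0}(R)$ then $k(XA/A)\le7^{n/m-1}$.
  \item $k(XA/A)\le\kappa:=f\,7^{n-1}$, and $\kappa^2|A|\le|V|^2/7$.
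 \end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be of type (i). By \cite[\S3]{FG},
\begin{equation}   \label{eq:sp}
 k(\Sp_{2a}(r))\le10.8\,r^a\ \text{ for $r$ odd},\qquad
 k(\Sp_{2a}(2))\le15.2\cdot2^a.
\end{equation}
As $|\Sp_{2a}(r)|<r^{2a^2+a}$, \eqref{eq:sub} bounds the class number in (a) by
$3.3\,r^{a^2+3a}$, respectively $3.9\cdot2^{a^2+3a}$. This suffices unless
$m\in\{2,3,4,8\}$. For $m=2$ we have a subgroup of $\fS_4$, with at most $5$
classes. For $m=3$ we have a subgroup of $3^2{:}\SL_2(3)$, with at most
$\sqrt{216\cdot10}<7^2$ classes. For $m=4$ we get at most $16\cdot5^{5/3}<7^3$, since
$\Sp_4(2)\cong\fS_6$. For $m=8$ we get at most $64\sqrt{1451520\cdot30}<7^7$.

Let $R$ be of type (ii). Each component lies in $X$ or is centralised by $X$, and
those of characteristic $p$ are centralised. Consider the permutation action on the
components, and then one component at a time. With Lemma~\ref{lem:cross}(a) we obtain
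\begin{equation}   \label{eq:wr}
 k(X/C_X(R))\le2^{t-1}k^*(S)^t\le2^{t-1}7^{t(m_0-1)}\le7^{m-1}.
\end{equation}

Parts (b) and (c) follow by applying (a) to one factor after another, because
$\sum(m_j-1)\le\prod m_j-1$. Finally $f^2\le q/7$, so
$\kappa^2|A|\le7^{2n-3}q^2\le q^{2n}/7$ if $n\ge2$, and
$\kappa^2|A|\le q^2/7$ if $n=1$.
\end{proof}

\begin{lem}   \label{lem:frob}
 For $x\in H$ we have $k(xAV)\le q+\max_{y\in xA}|C_V(y)|$.
\end{lem}

\begin{proof}
Fewer than $q$ irreducible characters of $AV$ are trivial on $V$. The others
correspond to the $A$-orbits on $\Irr(V)\setminus\{1\}$. The number of $x$-stable
orbits is the average number of fixed points of the elements $y\in xA$, and $y$
fixes $|C_V(y)|$ characters of $V$.
\end{proof}

\section{Constrained groups}   \label{sec:constr}

A group as in Theorem~B has only one $p$-block, so for $p$-solvable groups that
theorem holds by \cite{Na,GMRS,Ro1}. It remains to show the following.

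\begin{thm}   \label{thm:constr}
 If $C_G(O_p(G))\le O_p(G)$ and $G$ is not $p$-solvable, then $k(G)<|G|_p$.
\end{thm}

For the rest of this section $G$ is a counterexample of minimal order. Thus
$k(X)\le|X|_p$ for all smaller groups $X$ with $C_X(O_p(X))\le O_p(X)$. This includes
the proper subgroups of $G$ containing $O_p(G)$, and all smaller groups $UJ$ with
$U$ an $\FF_p$-space and $J\le\GL(U)$.

\subsection{First reductions}

\begin{lem}   \label{lem:first}
 We may assume that $G=VH$ with $V$ an $\FF_p$-space and $H\le\GL(V)$ irreducible.
 Moreover $H$ has no composition factor of characteristic $p$.
\end{lem}

\begin{proof}
Let $V=O_p(G)$. The group $G/\Phi(V)$ satisfies the hypothesis, and
$k(G)\le|\Phi(V)|k(G/\Phi(V))$. So $V$ is elementary abelian and $H=G/V$ acts
faithfully. We have $k(G)\le\sum k(H_\la)=k(V\rtimes H)$, summed over the $H$-orbits
on $\Irr(V)$, so we may assume that $G$ splits. If $V_1$ is a proper non-zero
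submodule, then $M=V_1C_H(V/V_1)$ and $G/M$ are smaller groups with
self-centralising $O_p$, and one of them is not $p$-solvable. This gives
$k(G)<|G|_p$. So $V$ is irreducible.

Suppose that $S^t$ is a chief factor with $S$ of characteristic $p$. Let $G_0$ be
the kernel of the action of $G$ on its $t$ simple factors. Apply
Lemma~\ref{lem:def}(b) to the image of $G_0$ in the automorphism group of the first
factor. The resulting subgroup still contains $V$ and covers the other factors, so
we can repeat the step. After $t$ steps we reach a proper subgroup containing $V$,
whence $k(G_0)<\tau^{-t}|G_0|_p$. By \eqref{eq:perm} we get $k(G)<|G|_p$.
\end{proof}

\subsection{The imprimitive case}
Suppose that $H$ permutes the summands of $V=W_1\oplus\cdots\oplus W_n$, $n\ge2$.
Choose this decomposition such that the stabiliser $H_1$ of $W_1$ acts primitively
on $W_1$. Let $N$ be the kernel of the permutation action and $T=H/N$. Put
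$\sigma=\sqrt{2/7}$.

\begin{lem}   \label{lem:cycle}
 Let $x\in H$ permute $W_1,\ldots,W_r$ cyclically, with $r\ge2$, and let $V'$ be
 their sum. Let $X\le\GL(V')$ be the image of a normal subgroup of $N$, and suppose
 that $x$ normalises $X$. Then $k(xXV')\le\sigma^r|V'||X|_p$.
\end{lem}

\begin{proof}
We count the $x$-invariant irreducible characters of $XV'$. First consider those
which are trivial on $V'$. Let $A_1\le\GL(W_1)$ be a maximal abelian normal subgroup
of the primitive group induced by $H_1$. Let $A_i\le\GL(W_i)$ be its conjugates and
$A=X\cap(A_1\times\cdots\times A_r)$. Passing through the summands one at a time,
Lemmas~\ref{lem:first} and~\ref{lem:proj}(c) give $k(X/A)\le\kappa^r$. For $y\in xX$
the group $C_A(y)$ embeds into $A_1$. So by Lemma~\ref{lem:coset}(b)
$$k(xX)\le\kappa^r|A_1|\le(\kappa^2|A_1|)^{r/2}\le7^{-r/2}|V'|.$$

For the other characters let $M_i\le X$ be the subgroup acting trivially on all
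$W_j$ with $j\ne i$, and put $\Gamma=\prod_iM_iW_i\unlhd XV'$. An $x$-invariant
character lies above an $x$-stable $X$-orbit of characters
$\psi=\psi_1\otimes\cdots\otimes\psi_r$ of $\Gamma$. An element of $xX$ fixes at most
$k(M_1W_1)\le|W_1||M_1|_p$ such $\psi$. By averaging over $xX$, this also bounds the
number of stable orbits.

If the orbit of $\psi$ is stable and $\psi$ is non-trivial on $V'$, then each $\psi_i$
lies above some $1\ne\la_i\in\Irr(W_i)$. By the Frattini argument the stabiliser of
$\psi$ in $XV'/\Gamma$ is a quotient of a subgroup $J\le X/M_1$ which fixes
$\la_2,\ldots,\la_r$. Now $X/M_1$ is faithful on $W_2\oplus\cdots\oplus W_r$. So $J$
acts on $V''=\bigoplus_{i\ge2}\ker\la_i$ with kernel a $p$-group, and minimality gives
$$k(J)\le|J|_p|V''|\le|X/M_1|_p\,|W_1|^{r-1}p^{1-r}.$$
This bounds the number of characters above $\psi$. Altogether
$$k(xXV')\le(7^{-r/2}+7^{1-r})|V'||X|_p\le\sigma^r|V'||X|_p.\qedhere$$
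\end{proof}

\begin{prop}
 The group $H$ is primitive.
\end{prop}

\begin{proof}
Assume not, and keep the notation above. For commuting $x,y\in T$ let $\phi(x,y)$ be
the number of their common fixed points. We claim that
\begin{equation}   \label{eq:pair}
 k_{NV}(x,y)\le\sigma^{n-\phi(x,y)}|V||N|_p.
\end{equation}
Let $V_1,V_2,\ldots$ be the sums over the orbits of $\langle x,y\rangle$ on the
summands. The subgroups $C_N(V_1\oplus\cdots\oplus V_j)(V_{j+1}\oplus\cdots)$ form a
series of $NV$ normalised by $x$ and $y$. Its factors have the form $X_jV_j$ with
$X_j\le\GL(V_j)$, and $\prod|X_j|_p=|N|_p$. Apply Lemma~\ref{lem:coset}(a),(b). An
orbit of length~$1$ contributes at most $k(X_jV_j)\le|V_j||X_j|_p$. On an orbit of
length $s>1$ the abelian group $\langle x,y\rangle$ induces a regular group, so one
of $x,y$ has no fixed point there. Refine the series along the cycles of this
element. Lemma~\ref{lem:cycle} then bounds the contribution by
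$\sigma^s|V_j||X_j|_p$, which proves the claim.

By Lemma~\ref{lem:coset}(c) and the transitivity of $T$,
$$k(G)=\frac1{|T|}\sum k_{NV}(x,y),\qquad
  k(VH_1)=\frac1{|T|}\sum\phi(x,y)\,k_{NV}(x,y).$$
Hence
$$k(G)\le\tfrac12k(VH_1)+\frac1{|T|}\sum_{\phi(x,y)\le1}
  \big(1-\tfrac12\phi(x,y)\big)k_{NV}(x,y).$$
The first term is at most $\frac12|G|_p$. Since $\sigma>\frac12$, by
\eqref{eq:pair} each term in the sum is at most $\sigma^n|G|_p$, and there are at
most $|T|k(T)$ of them. So the second term is at most $c|G|_p$, where
$c=\frac32\sigma^2=\frac37$ for $n=2$, $c=3\sigma^3<0.46$ for $n=3$, and
$c=5^{(n-1)/3}\sigma^n\le\frac{20}{49}$ for $n\ge4$. Thus $k(G)<|G|_p$, a
contradiction.
\end{proof}

\subsection{The primitive case}

\begin{proof}[Proof of Theorem~\ref{thm:constr}]
We use the notation of Section~\ref{subsec:prim}. There is a factor $R$, of degree
$m$ say, such that $H_0/N$ is not $p$-solvable, where $N=C_{H_0}(R)$. Then $m\ge4$.
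For $y\in H$ define $\theta(y)$ by $|C_V(y)|=|V|^{1-\theta(y)}$. We have
$\theta([y,g])\le2\theta(y)$, and $\theta(y)=1$ for $1\ne y\in A$. In particular
$\theta(y)\ge\frac12$ for $y\notin H_0$.

Suppose that $\nu\ge1$ and $\theta(y)\ge\nu/m$ for all $y\in xN$. By
Lemmas~\ref{lem:coset}(b), \ref{lem:proj}(b) and~\ref{lem:frob},
$$k(xNV)\le7^{n/m-1}\big(|V|q^{-\nu n/m}+q\big)\le|V|\,(q^{-\nu}+q^{1-m}).$$
Let $K/N$ be a Sylow $2$-subgroup of $H/N$ if $R$ is a $2$-group, and let $K=N$
otherwise. Then $k(VK)\le|V||N|_p$. Let $\cX$ be the set of classes of $H_0/N$ which
have no $H$-conjugate meeting $K/N$. For $x\in\cX$ we will choose a number $\nu=\nu_x$
as above. By Lemma~\ref{lem:proj}(a) at most $(f-1)7^{m-1}$ classes of $H/N$ lie
outside $H_0/N$. So Lemma~\ref{lem:coset}(d) gives
$$\frac{k(G)}{|V||N|_p}\le1+\sum_{x\in\cX}(q^{-\nu_x}+q^{1-m})
   +2(f-1)7^{m-1}q^{-m/2}.$$
It now suffices to show that
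\begin{equation}   \label{eq:crit}
 \Sigma:=\sum_{x\in\cX}(7^{-\nu_x}+7^{1-m})<|H/N|_p-1.
\end{equation}
This is clear for $f=1$. For $f\ge2$ the right hand side of the previous inequality
is at most $1+\Sigma/7+2/7$. Note that $|H/N|_p-1\ge6$.

\smallskip\noindent\emph{Factors of type \textup{(i)}.}
Let $\bar S$ be the image of $H_0$ in $\Sp_{2a}(r)$. It has a non-abelian composition
factor $S$ of order divisible by $p$, and $S\ne\PSL_2(7)$ by Lemma~\ref{lem:first}.
Then $k(S)/|S|\le1/56$. Indeed $k(S)\le|S|^{1/2}$ by \cite{GR}, and the five
remaining groups of order less than $56^2$ are checked directly. So by \eqref{eq:sub}
\begin{equation}   \label{eq:Sbar}
 k(\bar S)^2\le|\Sp_{2a}(r)|\,k(\Sp_{2a}(r))/56.
\end{equation}

Let $r$ be odd. Then $m\notin\{3,5,9\}$, because the order of $\Sp_{2a}(r)$ is
divisible by $p$. A non-central element of $R$ is conjugate to its multiples by all
$r$th roots of unity, so $\theta\ge1-1/r$ on $R\setminus\{1\}$. Taking commutators we
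see that $\nu_x=(r-1)m/2r$ is admissible. Now \eqref{eq:sp} and \eqref{eq:Sbar} give
$$\Sigma\le\tfrac87\,m^2k(\bar S)\,7^{-(r-1)m/2r}
  \le\tfrac87\cdot0.44\,r^{a^2+3a}\,7^{-(r-1)r^{a-1}/2}<5,$$
the largest value being attained for $m=27$.

Let $r=2$, so $a\ge3$. Let $y\in H_0$ represent a class in $\cX$. Then $y$ does not
act as a $2$-element on $\bar R$. If $(u,yu)=0$ for all $u\in(y-1)\bar R$, then
polarisation gives $(y-1)^4=0$ on $\bar R$, which is false. Hence there is $c\in R$
such that $u=[y,c]$ does not commute with $u^y$. So $-1\in\langle y,y^c\rangle$, and we
may take $\nu_x=m/2$. Also $|C_{\bar R}(y)|\le m^2/4$. Thus
$$\Sigma\le\tfrac14m^2k(\bar S)\,(7^{-m/2}+7^{1-m}).$$
As $k(\Sp_6(2))=30$ and $k(\Sp_8(2))=81$, \eqref{eq:Sbar} gives $k(\bar S)\le881$ and
$\Sigma<5.9$ for $a=3$, and $k(\bar S)<262000$ and $\Sigma<3$ for $a=4$. For $a\ge5$
we get $\Sigma<1$ from \eqref{eq:sp}.

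\smallskip\noindent\emph{Factors of type \textup{(ii)}.}
Let $L\le R$ be a component, and let $y\in H_0$ normalise but not centralise $L$. The
$L$-homogeneous components of $V\otimes\overline\FF_p$ are Galois conjugate, so $y$
fixes all of them or none. In the second case $\theta(y)\ge\frac12$. In the first, $y$
acts on a component $U\otimes U'$ as $g\otimes h$, where $U$ is irreducible for $L$ and
$g$ is non-scalar. Filtering $U'$ by an $h$-stable flag shows that
$\theta(y)\ge\nu(g)/m_0$.

Let $t=1$. Then $p$ divides $|S|$. If Lemma~\ref{lem:cross}(b) applies, we may take
$\nu_x=1$ for three classes and $\nu_x=\nu_0$ for the others. Hence
$\Sigma\le\frac87\cdot\frac92+3(7^{-1}+7^{-3})<6$. Otherwise $U$ is the deleted
permutation module of $\fA_c$, which is defined over $\FF_p$. If $x$ has $c-j$ cycles,
its eigenspaces on $U$ have dimension at most $c-j$. So we may take
$\nu_x=\max\{1,j-2\}$. There are at most $2^j$ such classes, whence
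$$\Sigma\le\sum_{j\ge1}2^j7^{-\max\{1,j-2\}}+k^*(S)7^{1-m}<4.$$

Let $t\ge2$, and suppose that $y\in H_0$ does not normalise $L$. Choose generators
$g_1,g_2$ of $L$. On an irreducible constituent $U\otimes U'$ for $LL^y$ the
commutators $[y,g_i]$ act as $g_i\otimes h_i$. Their common fixed space is a space of
homomorphisms from $U^*$ to $U'$ for the free group on two generators. So it has
dimension at most $\dim U'/m_0$. The commutators lie in
$\langle y,y^{g_1},y^{g_2}\rangle$, and therefore $3\theta(y)\ge1-m_0^{-2}\ge\frac34$.
Hence $\nu_x=m/\max\{4,m_0\}$ is admissible for all $x\in\cX$.

If $t=2$ then $p$ divides $|S|$, so $|H/N|_p\ge49$ and $m_0\ge4$. By \eqref{eq:wr} and
Lemma~\ref{lem:cross}(a),
$\Sigma\le2(\frac92)^2\,7^{m_0}(7^{-m_0}+7^{1-m})<41$. Let $t\ge3$. Either $m_0\ge4$, or
$p\nmid|S|$ and $t\ge p$. In both cases $\nu_x\ge tm_0$, and \eqref{eq:wr} gives
$\Sigma<1$. So \eqref{eq:crit} holds in all cases.
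\end{proof}

\section{Blocks and normal subgroups}   \label{sec:normal}

Let $\cO$ be a sufficiently large complete discrete valuation ring of
characteristic~$0$ with algebraically closed residue field $\Bbbk$ of
characteristic~$p$. Blocks are primitive central idempotents. The fusion system of a
block $B$ is denoted by $\cF_B$. We refer to \cite{AKO,Li,NT} for standard facts.

\subsection{Fusion systems}
Let $N\unlhd G$, and let $B$ be a block of $G$ covering the block $b$ of $N$. We can
choose maximal Brauer pairs $(D,E_D)$ for $B$ and $(D_0,e_{D_0})$ for $b$ such that
$D_0=D\cap N$ and $E_{D_0}$ covers $e_{D_0}$. Here $(R,E_R)$ and $(R,e_R)$ denote the
subpairs. Then $E_R$ covers $e_R$ for all $R\le D_0$. Indeed, for $R'=N_{D_0}(R)$ we
have $\Br_{R'}(E_Re_R)E_{R'}e_{R'}=E_{R'}e_{R'}$, and we use induction on $|D_0:R|$.

\begin{lem}   \label{lem:fusion}
 In this situation the following hold.
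 \begin{enumerate}[\rm(a)]
  \item $O_p(\cF_b)\le O_p(\cF_B)$.
  \item If $G/N$ is abelian then $O_p(\cF_B)\cap N\le O_p(\cF_b)$.
  \item If $G/N$ is abelian and $R\le D_0$, then $\Aut_{\cF_B}(R)$ and
   $\Aut_{\cF_b}(R)$ have the same largest perfect subgroup.
 \end{enumerate}
\end{lem}

\begin{proof}
A subgroup is normal in a saturated fusion system if and only if it has a central
series of strongly closed subgroups \cite[Prop.~I.4.6]{AKO}.

(a) Let $Q$ be a term of the upper central series of $O_p(\cF_b)$. Let $u\in Q$ and
${}^g(u,E_u)=(v,E_v)$ with $v\in D$, so $v\in D_0$. Both ${}^ge_u$ and $e_v$ are covered
by $E_v$. Adjusting $g$ by an element of $C_G(v)$ we may assume that ${}^ge_u=e_v$. Then
$g$ stabilises $b$, so $g=nh$ with $n\in N$ and $h\in N_G(D_0,e_{D_0})$. Now $h$
normalises $Q$, and $Q$ is strongly closed in $\cF_b$. So $v\in Q$, as required.

(b) The blocks of $C_G(R)$ covering $e_R$ are the twists $\zeta E_R$ by linear
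characters $\zeta:G/N\to\Bbbk^\times$ (see \cite[Lemma~2.2]{KM13}). Twisting preserves
inclusions of Brauer pairs. Let $Q$ be a term of the upper central series of
$O_p(\cF_B)$, let $u\in Q\cap N$, and let ${}^n(u,e_u)=(v,e_v)$ with $n\in N$ and
$v\in D_0$. Then ${}^nE_u=\zeta E_v$ for some $\zeta$. Hence $(D,\zeta E_D)$ is a maximal
$B$-pair, say ${}^h(D,E_D)$, and it defines the same fusion system on $D$ as $(D,E_D)$.
So $h$ normalises $Q$. As $h^{-1}n$ induces a morphism $\langle u\rangle\to D$ in
$\cF_B$, we get $v\in Q\cap N$.

(c) Let $W^+$ be the image of $N_G(R,e_R)$ in $\Aut(R)$. It contains $\Aut_{\cF_b}(R)$
as a normal subgroup with abelian quotient. It permutes the blocks of $C_G(R)$ covering
$e_R$, commuting with the transitive twisting action, so it acts on them through an
abelian group. The stabiliser of $E_R$ is $\Aut_{\cF_B}(R)$.
\end{proof}

The next lemma is where we need \cite{OAI}: for every block of a finite group, the
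number of irreducible Brauer characters equals the number of conjugacy classes of
weights.

\begin{lem}   \label{lem:awc}
 Let $Q=O_p(\cF_B)$ and view $B'=E_Q$ as a block of $G'=N_G(Q,E_Q)$. Then $B'$ has
 defect group $D$, and $k(B')=k(B)$.
\end{lem}

\begin{proof}
By \cite[Thm.~IV.3.19]{AKO} the block $B'$ has defect group $D$ and fusion system
$\cF:=\cF_B$. Given the weight conjecture, $k(B)$ is determined by $\cF$ and the
K\"ulshammer--Puig classes $\alpha_R\in H^2(\Aut_\cF(R),\Bbbk^\times)$ of the centric
subgroups $R$, see \cite[\S\S1,4]{KLLS}. So it suffices to show that these agree with
the classes $\alpha'_R$ of $B'$. If $Q\le R$ this is clear, as $N_G(R,E_R)\le G'$. In
general let $\Gamma$ be the stabiliser of $R$ in $\Aut_\cF(RQ)$. Restriction
$\Gamma\to\Aut_\cF(R)$ is surjective since $Q$ is normal in $\cF$, and its kernel is a
$p$-group since $R$ is centric. So inflation along this map is injective on
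$H^2(-,\Bbbk^\times)$. By \cite[Thm.~8.14.5]{Li} the inflation of $\alpha_R$ is the
restriction of $\alpha_{RQ}$, and likewise for $\alpha'$. Hence $\alpha_R=\alpha'_R$.
\end{proof}

\subsection{Automorphisms of a block}
For a $G$-stable block $b$ of $N\unlhd G$ let $G[b]\unlhd G$ be the group of elements
acting on $\cO Nb$ by inner automorphisms. By Dade \cite{Da} (see
\cite[Thm.~3.5]{Mu}), each block of $G[b]$ covering $b$ is covered by a unique block
of $G$.

\begin{lem}   \label{lem:dade}
 Suppose that $G=G[b]$. The blocks $B$ of $G$ covering $b$ correspond bijectively to
 the blocks $\beta$ of a twisted group algebra of $G/N$ over $\Bbbk$. Viewing $\beta$ as
 a block of a central $p'$-extension of $G/N$, we have $k(B)\le k(b)k(\beta)$, and the
 defect groups satisfy $|D_B|=|D_b||D_\beta|$.
\end{lem}

\begin{proof}
Let $Z=Z(\cO Nb)$, and let $C$ be the centraliser of $N$ in $\cO Gb$. Then
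$C=\bigoplus_{x\in G/N}Zu_x$ with units $u_x$, and $\cO Gb\cong\cO Nb\otimes_ZC$. The
quotient $\bar C=C/J(Z)C$ is a twisted group algebra of $G/N$. Its central idempotents
lift uniquely to $Z(C)=Z(\cO Gb)$, which gives the bijection. The simple $B$-modules are
the tensor products of a simple $b$-module and a simple $\beta$-module. Comparing the
least $p$-parts of their dimensions gives the orders of the defect groups.

For $\theta\in\Irr(b)$ with central character $\omega$ put
$C_\theta=CB\otimes_{Z,\omega}\cO$. The number of characters in $B$ above $\theta$ is
the rank of $Z(C_\theta)$. This is a pure sublattice of $C_\theta$, so its rank is at
most $\dim Z(\bar C\beta)=k(\beta)$.
\end{proof}

\begin{lem}   \label{lem:outer}
 Let $b$ be an $X$-stable block of $L\unlhd X$, whose defect group $D$ has a unique
 maximal abelian normal subgroup $A$. Let $W$ and $Y$ be the images of $N_L(A,e_A)$ and
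 $N_X(A,e_A)$ in $\Aut(A)$. Then $X/X[b]$ has a normal series whose factors are a
 $p$-group, a section of $\Hom(W,\Bbbk^\times)$ and a quotient of $Y/W$. In particular
 $$|X:X[b]|_{p'}\le|Y:W_0|_{p'},$$
 where $W_0$ is the largest perfect subgroup of $W$.
\end{lem}

\begin{proof}
Put $N=N_X(A,e_A)$ and $C=C_N(A)$. By the Frattini argument $X=LN$, so
$X/LC\cong Y/W$. The block $e_A$ has central defect group $C_D(A)=A$, hence a unique
simple module $U$. This module defines a central extension of $N/C_L(A)$ by
$\Bbbk^\times$. The subgroups $C/C_L(A)$ and $W$ of $N/C_L(A)$ commute, so commutators
of lifts give a homomorphism $C\to\Hom(W,\Bbbk^\times)$. It suffices to show that every
$p'$-element $c$ in its kernel lies in $X[b]$.

Let $X_1=L\langle c\rangle$ and $n=|X_1:L|$. The $n$ extensions of $U$ to
$C_{X_1}(A)=C_L(A)\langle c\rangle$ are projective modulo $A$. So they lie in distinct
blocks $E_1,\ldots,E_n$, which are twists of each other and have sum $e_A$. By the
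choice of $c$, all $E_i$ are stable under $N_{X_1}(A,e_A)$. As $\Br_D(e_A)\ne0$, each
$(A,E_i)$ is contained in a pair $(D,E_i')$. This is a maximal pair of some block $B_i$
of $X_1$ covering $b$. If $B_i=B_j$, then an element of $N_{X_1}(D)$ conjugates $E_i'$
to $E_j'$. It normalises $A$ and maps $E_i$ to $E_j$, so it fixes $e_A$, and $i=j$.
Thus $n$ blocks of $X_1$ cover $b$. By Dade's result and Lemma~\ref{lem:dade} there are
at most $|X_1[b]:L|$ such blocks. Hence $c\in X[b]$.
\end{proof}

\section{Blocks of quasi-simple groups}   \label{sec:qs}

Throughout this section $L$ is the universal covering group of a non-abelian simple
group $S$, and $b$ is a block of $L$ with defect group $D$. Let $\bar b$ be the block of
$L/Z(L)_p$ dominated by $b$, with defect group $\bar D=D/Z(L)_p$. For
$X=L\rtimes\Aut(L)_b$ we set $m(b):=|X:X[b]|_{p'}$.

\begin{thm}   \label{thm:qs}
 If $D\not\le Z(L)$ and $O_p(\cF_b)\le Z(L)$, then $\tau\,m(b)\,k(\bar b)<|\bar D|$.
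\end{thm}

We assume these hypotheses from now on. They imply that $D$ is non-abelian.

\subsection{Multipartitions}
Let $\cP(x)=\prod_{j\ge0}\prod_{i\ge1}(1-x^{ip^j})^{-1}$, and let $\Pi(u,w)$ be the
coefficient of $x^w$ in $\cP(x)^u$.

\begin{lem}   \label{lem:part}
 Let $u\ge p$. Then $\Pi(u,w)\le u^w$ for all $w$, and
 $11(p-1)w\,\Pi(u,w)\le p\,u^w$ for $w\ge p$.
\end{lem}

\begin{proof}
We have $\log\cP(x)=\sum c_jx^j/j$ with $0\le c_j\le7^{j-1}$. This gives the first
claim. It also shows that $\Pi(u,w)$ is a polynomial in $u$ of degree $w$ with
non-negative coefficients, so for the second claim we may assume that $u=p$. As
$\cP(0.4)<2.22$ we have $\Pi(p,w)/p^w\le2.22^p(0.4p)^{-w}$. This suffices unless $p=7$
and $w\le9$. The remaining values are $\Pi(7,7)=12412$, $\Pi(7,8)=32354$ and
$\Pi(7,9)=80710$.
\end{proof}

\subsection{Sporadic and alternating groups, and defining characteristic}

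\begin{prop}
 Theorem~\ref{thm:qs} holds if $S$ is sporadic, alternating or of characteristic $p$.
\end{prop}

\begin{proof}
Here $Z(L)_p=1$, $k(b)\le k(S)$ and $m(b)\le|\Out(S)|$. If $S$ is sporadic then it is
one of $He$, $O'N$, $Fi_{24}'$, $J_4$, $M$, and $|D|\ge343$. By \cite{Atl} we have
$k(S)|\Out(S)|\le194$ unless $S=Fi_{24}'$. In that case $m(b)\le2$, and no $7$-block
contains more than $100$ characters. Now note that $200\tau<343$.

If $S$ is alternating then $D$ is a Sylow subgroup of $\fS_{pw}$, where the weight $w$
is at least $p$. The characters of $b$ are labelled by partitions or bar partitions with
given core and weight $w$. There are at most $\Pi(p,w)$ labels, each belonging to at
most two characters, see \cite{Ol93}. As $m(b)\le2$, Lemma~\ref{lem:part} applies.

If $S$ is of characteristic $p$ then $D$ is a Sylow subgroup \cite[Thm.~6.18]{CE04}. So
$S$ is not of type $A_1$, and Lemma~\ref{lem:def}(a) applies.
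\end{proof}

\subsection{Non-defining characteristic}
Suzuki and Ree groups and the groups of Lie type with exceptional multiplier have
abelian Sylow $p$-subgroups. So we are left with $L=\bG^F$, where $\bG$ is simple and
simply connected and $F$ is a Frobenius endomorphism for a field $\FF_q$ with $p\nmid q$.
Let $\bG\le\tilde\bG$ be a regular embedding, with $\tilde\bG=\GL_n$ in type $A$, and put
$\tL=\tilde\bG^F$. Let $\tb$ be a block of $\tL$ covering $b$, with defect group $\tD$
such that $D=\tD\cap L$. By Lemma~\ref{lem:fusion}(b),
\begin{equation}   \label{eq:Op}
 O_p(\cF_\tb)\cap L\le Z(L).
\end{equation}
Put $\delta=|\tL_b:\tL_b[b]|_{p'}\le m(b)$. Note that $\tL_b[b]$ fixes every character
in $b$.

We use Enguehard's Jordan decomposition \cite[Thm.~1.4]{En08}, \cite[Thm.~1.4]{En13}.
Suppose that $\tb$ belongs to the semisimple $p'$-element $s$ of the dual group, and let
$\bH$ be dual to the (connected) centraliser of $s$. Then there is a unipotent block $c$
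of $\bH^F$ with $k(c)=k(\tb)$ and $\cF_c\cong\cF_\tb$.

\begin{prop}
 Theorem~\ref{thm:qs} holds if $p\nmid|Z(L)|$.
\end{prop}

\begin{proof}
Here $LZ(\tL)$ has index $|Z(L)|$ in $\tL$. So $\tD=Z(\tL)_p\times D$, and
$O_p(\cF_\tb)=Z(\tL)_p$ by \eqref{eq:Op}. Each character in $b$ lies below at least
$|Z(\tL)_p|$ characters of $\tb$, and each of these lies above at most $\delta$
characters of $b$. Thus
\begin{equation}   \label{eq:ratio}
 k(b)/|D|\le\delta\,k(\tb)/|\tD|,
\end{equation}
and $\delta\le4$ unless $\bG$ is of type $A$.

\emph{Reduction to simple factors.} As $p$ is good, $[\bH,\bH]$ has fundamental group
of order prime to $p$. Suppose that $\bH$ has a component of type $\SL_w(\eps Q)$ with
$p\mid(w,Q-\eps)$. Its only unipotent block is the principal one. So by transfer the
derived subgroup of a defect group of $c$ contains a non-trivial central element of
$\bH^F$. This contradicts $O_p(\cF_\tb)\cap\tD'=1$. Hence by \cite[Thm.~17.7]{CE04} the
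block $c$, with its fusion system, is the product of $\cO Z(\bH^F)_p$ and unipotent
blocks of simple adjoint groups. Since $|Z(\bH^F)_p|\ge|Z(\tL)_p|$, none of the latter
has a non-trivial normal subgroup in its fusion system. Let $c_1,\ldots,c_h$ be those of
positive defect. Their defect groups $D_i$ are non-abelian, and
$$D\cong\prod D_i,\qquad k(\tb)/|\tD|=\prod\Lambda_i^{-1},\quad
  \text{where }\Lambda_i:=|D_i|/k(c_i).$$

Let $(\bM_i,\la_i)$ be the unipotent cuspidal pair labelling $c_i$. By
\cite[Thm.~4.4]{CE94} and \cite[\S3]{BMM}, $A_i=Z(\bM_i)^F_p$ is homocyclic, of exponent
$u$ say. Its automiser $W_i$ in $\cF_{c_i}$ is the relative Weyl group of $(\bM_i,\la_i)$
in its reflection representation, and $D_i$ is an extension of $A_i$ by a Sylow
$p$-subgroup of $W_i$. One of the following holds.
\begin{enumerate}[(i)]
 \item $W_i=\fS_w$ with $p\nmid w$ and $w>p$, and $A_i$ has rank $w-1$.
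 \item $W_i=G(e,1,w)$ or $G(e,2,w)$ with $1<e\mid(p-1)$ and $w\ge p$, and $A_i$ has
  rank $w$.
 \item $p=7$, $q\equiv\pm1\pmod7$, $c_i$ is the principal block of $E_r(q)$ with
  $r\in\{7,8\}$, and $W_i$ is the Weyl group.
\end{enumerate}

\emph{Numbers of characters.} By \cite{Ol84} and \cite[Props.~5.4, 5.5]{Ma}, the number of
characters in a unipotent block of weight $w$ of a general linear, unitary, symplectic
or orthogonal group is the coefficient of $x^w$ in a product like $\cP(x)^u$, with
exponents at most $u$. Hence $k(c_i)\le\Pi(u,w)/u$ in case (i). In case (ii) we have
$k(c_i)\le\Pi(u,w)$ in type $A$, and $k(c_i)\le2\Pi(u,w)$ otherwise.

In case (iii) the centraliser of a $7$-element of the dual group is a Levi subgroup, with
at most $76$, respectively $166$, unipotent characters. The number of classes of
$7$-elements is the average of $|T_v|_7$ over the maximal tori $T_v$, $v\in W_i$. We have
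$|T_v|_7\le7u^{d(v)}$, where $d(v)$ is the dimension of the fixed space of $\pm v$. The
average of $u^{d(v)}$ is $\prod_j(u+m_j)/(m_j+1)$, where the $m_j$ are the exponents of
$W_i$. For $u=7$ this is $64$, respectively $39$. Since $|D_i|=7u^r$, we get
$\Lambda_i\ge7^7/(76\cdot64)>147$ and $\Lambda_i\ge7^8/(166\cdot39)>147$. With
Lemma~\ref{lem:part} we obtain
\begin{equation}   \label{eq:slack}
 \Lambda_i\ge3p^2\ \text{ always},\qquad
 \Lambda_i\ge11p(p-1)\ \text{ if $\bG$ is of type $A$}.
\end{equation}

\emph{Automorphisms.} A non-trivial $p$-element of $W_i$ has minimal polynomial of degree
at least $p-1$ on $\Omega_1(A_i)$. An abelian normal subgroup of $D$ acts quadratically on
$A=\prod A_i$, so it lies in $A$. Thus Lemma~\ref{lem:outer} applies with
$X=L\rtimes\Aut(L)_b$. By Lemma~\ref{lem:fusion}(c), $W_0=\prod W_{0,i}$, where $W_{0,i}$
is the largest perfect subgroup of $W_i$. The $\Omega_1(A_i)$ are absolutely irreducible
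and pairwise non-isomorphic $W_0$-modules, so they are permuted by $Y$.

The normaliser of $W_{0,i}$ in $\GL(\Omega_1(A_i))$ is $\FF_p^\times W_i$ in cases (i) and
(iii), as one sees from the outer automorphism groups of $\fA_w$, $\Sp_6(2)$ and
$2.O_8^+(2)$. In case (ii) it permutes the eigenlines of the solvable radical of
$W_{0,i}$, and is equal to $\FF_p^\times G(e,1,w)$. In all cases $W_{0,i}$ has index
dividing $2(p-1)$ in it. Moreover $Y/W_0$ is solvable, since $\Out(L)$ and $W/W_0$ are. So
it permutes the $h$ factors as a group of order at most $3^{h-1}$, by \cite{Di}. The kernel
of $\Aut(A)\to\Aut(\Omega_1(A))$ is a $p$-group, and therefore
$$m(b)\le(2(p-1))^h\min\{h!,3^{h-1}\}.$$

By \eqref{eq:ratio} we must show that $\tau\,m(b)\,\delta<\prod\Lambda_i$. Outside type
$A$ this follows from \eqref{eq:slack} and $\delta\le4$. In type $A$ with $h\le2$ we use
$\delta\le m(b)$, together with $4\tau<11$ and $64\tau<11^2$. For $h\ge3$ note that the
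$p'$-elements of $Y/W_0$ have order at most $2^{h-1}\cdot2(p-1)$. As $\tL/L$ is cyclic,
Lemma~\ref{lem:outer} gives $\delta\le4^h(p-1)^2$. Hence
$$\frac{\tau\,m(b)\,\delta}{\prod\Lambda_i}
  \le\frac\tau3\Big(\frac{24}{11p}\Big)^h(p-1)^2<1.\qedhere$$
\end{proof}

\subsection{Linear and unitary groups with $p$ dividing the order of the centre}
The following result completes the proof of Theorem~\ref{thm:qs}.

\begin{prop}
 Theorem~\ref{thm:qs} holds if $L=\SL_n(\eps q)$ with $p\mid(n,q-\eps)$.
\end{prop}

\begin{proof}
Write $C_\tL(s)=\prod_i\GL_{w_i}((\eps q)^{d_i})$ and $u_i=|(\eps q)^{d_i}-1|_p$. By
\cite{FS,Bro}, $\tD$ is a Sylow $p$-subgroup of $C_\tL(s)$ and $\cF_\tb$ is the fusion
system of this group. Furthermore $\Irr(\tb)$ is labelled by the classes of pairs
$(t,\la)$, where $t\in C_\tL(s)$ is a $p$-element and $\la$ is a unipotent character of
$C_\tL(st)$. In particular $k(\tb)\le\prod\Pi(u_i,w_i)$.

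The group $O_p(\cF_\tb)$ contains the $p$-part of the centre of each factor, and the Sylow
$p$-subgroup of each factor with $w_i<p$. By \eqref{eq:Op} its abelian subgroups have rank
at most~$2$. So we may assume that $w_1\ge p$, that there are at most two factors, and that
$w_2=1$ or $w_2\ge p$ if there are two. Put $\gamma=4$ if $w_2\ge p$, and $\gamma=1$
otherwise.

Let $\tA=\prod C_{u_i}^{w_i}$ be the toral part of $\tD$ and $A=\tA\cap L$. If $x$ lies in
an abelian normal subgroup of $D$ then $[\tA,x,x,x]=1$, which forces $x\in\tA$. So
Lemma~\ref{lem:outer} applies to $A$, and $W_0=\prod\fA_{w_i}$ by
Lemma~\ref{lem:fusion}(c). The group $\Omega_1(A)$ acts on the natural module by
$w=\sum w_i$ distinct linear characters. Automorphisms of $L$ preserve this module up to
duality and Galois conjugation. Hence $Y$ acts on $\Omega_1(A)$ through
$\FF_p^\times\times\fS_w$, and the elements of $\tL$ act through $\fS_w$. Since
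$|N_{\fS_w}(W_0):W_0|\le2\gamma$, we get
$$m(b)\le2\gamma(p-1),\qquad\delta\le2\gamma.$$

Let $Z=Z(L)_p$ and $Z^*=\Irr(\tL/L)_p$. Identify $Z^*$ with the group of scalar
$p$-elements $z$; it acts on labels by $t\mapsto tz$. Let $g$ be the $p$-part of
$\gcd(w_i)$. Taking determinants in the factors shows that the stabiliser $Z^*_\psi$ of
$\psi\in\Irr(\tb)$ has order at most $g$. If $Z^*_\psi\ne1$, then the label of $\psi$ is
invariant under the $p$th roots of unity. Raising eigenvalues to the $p$th power shows that
there are at most $k':=\prod\Pi(u_i,w_i/p)$ such characters. We put $k'=0$ if $g=1$.

The central character of $\psi$ on $Z$ is given by $\det t$. The $p$-part of the centre of
the $i$th factor acts on labels by multiplication. It changes $\det t$ by arbitrary $w_i$th
powers of scalar $p$-elements. So at most $g\,k(\tb)/|Z|$ characters of $\tb$ have $Z$ in
their kernel.

Each $\psi$ lies above at most $\delta|Z^*_\psi|$ characters of $b$, and these also lie
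below the $|Z^*:Z^*_\psi|$ twists of $\psi$. Therefore
$$k(\bar b)\le\frac\delta{|Z^*|}\sum_{Z\le\ker\psi}|Z^*_\psi|^2
  \le\frac\delta{|Z^*|}\Big(\frac{g\,k(\tb)}{|Z|}+g^2k'\Big).$$
We have $|\bar D|\ge|\tD|/(|Z^*||Z|)$, $|Z|\le u_1$ and $g\le w_1$. We apply
Lemma~\ref{lem:part} to each factor. A second factor with $w_2\ge p$ divides both terms by
more than $\gamma^2$. Thus
$$\frac{k(\bar b)}{|\bar D|}
  \le\frac\delta{\gamma^2}\Big(\frac1{11(p-1)}+\frac{w_1^2\,7^{1-6w_1/7}}p\Big)
  <\frac\delta{10\gamma^2(p-1)}.$$
It follows that $\tau\,m(b)\,k(\bar b)/|\bar D|<4\tau/10<1$.
\end{proof}

\section{Bounding the number of characters in a block}   \label{sec:main}

We are now in a position to prove Theorem~A.

\begin{thm}
 Let $p\ge7$ and let $B$ be a $p$-block of a finite group $G$ with defect group $D$. Then
 $k(B)\le|D|$, with strict inequality if $D$ is non-abelian.
\end{thm}

\begin{proof}
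Choose a counterexample with $|G:O_{p'}(G)|$ minimal. We use two standard reductions. By
Fong--Reynolds, $B$ may be replaced by a block of the stabiliser of any block of a normal
subgroup which it covers. Secondly, suppose that $B$ covers a $G$-stable nilpotent block of
$N\unlhd G$ with defect group $Q$. By K\"ulshammer--Puig (see \cite[Prop.~2.2]{EKKS}), $B$ is
then Morita equivalent to a block with defect group $D$ of a central $p'$-extension of a
group of order $|Q||G:N|$. Applying both to $O_{p'}(G)$, we may assume that $O_{p'}(G)$ is
central. Then no proper subgroup containing $Z(G)$ has a block which is a counterexample. So
every block of a normal subgroup covered by $B$ is $G$-stable, and Lemma~\ref{lem:awc} shows
that $O_p(\cF_B)=O_p(G)$.

Suppose that $G$ has no components. Then $C_G(O_p(G))\le O_p(G)\times O_{p'}(G)$. So $D$ is a
Sylow $p$-subgroup and $k(B)\le k(G/O_{p'}(G))$, which contradicts Theorem~B.

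So let $L_1,\ldots,L_t$, $t\ge1$, be the components of $G$, and put
$N=O_{p'}(G)L_1\cdots L_t$. Let $b$ and $b_i$ be the blocks of $N$ and $L_i$ covered by $B$.
If some $b_i$ had central defect, then $B$ would cover a nilpotent block of the product of
$O_{p'}(G)$ with the conjugates of $L_i$. The second reduction would then give a smaller
counterexample. By Lemma~\ref{lem:fusion}(a),
$$O_p(\cF_{b_i})\le O_p(G)\cap L_i\le Z(L_i).$$
Let $\hat b_i$ be the block of the universal covering group of $L_i$ which dominates $b_i$.
Then $\cF_{b_i}$ is the quotient of $\cF_{\hat b_i}$ by a central subgroup
\cite[Thm.~1.22]{Sa}. So Theorem~\ref{thm:qs} applies to $\hat b_i$. The block of $N/Z(N)_p$
dominated by $b$ is the tensor product of the blocks $\bar b_i$ of the groups
$L_i/Z(L_i)_p$. Using Lemma~\ref{lem:dade} for the central subgroup $Z(N)_p$, we obtain
\begin{equation}   \label{eq:comp}
 k(b)\prod_{i=1}^t\tau\,m(\hat b_i)<|D_b|.
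\end{equation}

Let $K=G[b]$, and let $B_1$ be the block of $K$ covered by $B$. The block $\beta$ attached to
$B_1$ by Lemma~\ref{lem:dade} belongs to a central $p'$-extension of $K/N$. By minimality
$k(\beta)\le|D_\beta|$, so
$$k(B_1)\le k(b)\,|D_{B_1}|/|D_b|.$$
Since $B$ is the only block covering the $G$-stable block $B_1$, we have
$|D|=|D_{B_1}||G:K|_p$ by \cite[Ch.~5, Thm.~5.16]{NT}.

Let $G_0$ be the kernel of the action of $G$ on its components. An element of $G_0$ which
induces an inner automorphism on each of the block algebras of the $\hat b_i$ lies in $K$.
Hence $|G_0K:K|\le|G:K|_p\prod m(\hat b_i)$. By \eqref{eq:perm}, every subgroup of $G/K$
therefore has at most $|G:K|_p\prod\tau\,m(\hat b_i)$ conjugacy classes. This bounds the
number of characters of $G$ above any character of $K$. With \eqref{eq:comp} we conclude
that
$$k(B)\le k(B_1)\,|G:K|_p\prod_{i=1}^t\tau\,m(\hat b_i)<|D_{B_1}||G:K|_p=|D|,$$
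a contradiction.
\end{proof}

\begin{rem}   \label{rem:small}
Section~\ref{sec:normal} and the reductions just made do not use that $p\ge7$. The numerical
estimates do. For $p=5$, Lemma~\ref{lem:cycle} no longer gives $\tau\sigma<1$, the
normalisers of small extra-special $2$-groups need separate treatment, and the margin in
Lemma~\ref{lem:part} is too small. Moreover bad primes enter in Section~\ref{sec:qs}. We
make no claim for $p\le5$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AKO}
{\sc M. Aschbacher, R. Kessar, B. Oliver}, \emph{Fusion Systems in Algebra and Topology}.
Cambridge University Press, 2011.

\bibitem{Br}
{\sc R. Brauer}, Representations of finite groups. In: \emph{Lectures on Modern
Mathematics I}, Wiley, 1963, 133--175.

\bibitem{BF}
{\sc R. Brauer, W. Feit}, On the number of irreducible characters of finite groups in a given
block. Proc. Nat. Acad. Sci. U.S.A. {\bf45} (1959), 361--365.

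\bibitem{Bro}
{\sc M. Brou\'e}, Les $\ell$-blocs des groupes $\GL(n,q)$ et $U(n,q^2)$ et leurs structures
locales. Ast\'erisque {\bf133--134} (1986), 159--188.

\bibitem{BMM}
{\sc M. Brou\'e, G. Malle, J. Michel}, Generic blocks of finite reductive groups.
Ast\'erisque {\bf212} (1993), 7--92.

\bibitem{CE94}
{\sc M. Cabanes, M. Enguehard}, On unipotent blocks and their ordinary characters. Invent.
Math. {\bf117} (1994), 149--164.

\bibitem{CE99}
{\sc M. Cabanes, M. Enguehard}, On blocks of finite reductive groups and twisted induction.
Adv. Math. {\bf145} (1999), 189--229.

\bibitem{CE04}
{\sc M. Cabanes, M. Enguehard}, \emph{Representation Theory of Finite Reductive Groups}.
Cambridge University Press, 2004.

\bibitem{Atl}
{\sc J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson}, \emph{Atlas of
Finite Groups}. Clarendon Press, 1985.

\bibitem{Da}
{\sc E. C. Dade}, Block extensions. Illinois J. Math. {\bf17} (1973), 198--272.

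\bibitem{Di}
{\sc J. D. Dixon}, The Fitting subgroup of a linear solvable group. J. Austral. Math. Soc.
{\bf7} (1967), 417--424.

\bibitem{EKKS}
{\sc C. W. Eaton, R. Kessar, B. K\"ulshammer, B. Sambale}, $2$-blocks with abelian defect
groups. Adv. Math. {\bf254} (2014), 706--735.

\bibitem{En08}
{\sc M. Enguehard}, Vers une d\'ecomposition de Jordan des blocs des groupes r\'eductifs
finis. J. Algebra {\bf319} (2008), 1035--1115.

\bibitem{En13}
{\sc M. Enguehard}, Towards a Jordan decomposition of blocks of finite reductive groups.
arXiv:1312.0106.

\bibitem{FS}
{\sc P. Fong, B. Srinivasan}, The blocks of finite general linear and unitary groups. Invent.
Math. {\bf69} (1982), 109--153.

\bibitem{FG}
{\sc J. Fulman, R. Guralnick}, Bounds on the number and sizes of conjugacy classes in finite
Chevalley groups with applications to derangements. Trans. Amer. Math. Soc. {\bf364} (2012),
3023--3070.

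\bibitem{Ga}
{\sc P. X. Gallagher}, The number of conjugacy classes in a finite group. Math. Z. {\bf118}
(1970), 175--179.

\bibitem{GaM}
{\sc M. Garonzi, A. Mar\'oti}, On the number of conjugacy classes of a permutation group.
J. Combin. Theory Ser. A {\bf133} (2015), 251--260.

\bibitem{GMRS}
{\sc D. Gluck, K. Magaard, U. Riese, P. Schmid}, The solution of the $k(GV)$-problem.
J. Algebra {\bf279} (2004), 694--719.

\bibitem{GuM}
{\sc R. Guralnick, A. Mar\'oti}, On the non-coprime $k(GV)$-problem. J. Algebra {\bf385}
(2013), 80--101.

\bibitem{GR}
{\sc R. Guralnick, G. R. Robinson}, On the commuting probability in finite groups. J. Algebra
{\bf300} (2006), 509--528.

\bibitem{GS}
{\sc R. Guralnick, J. Saxl}, Generation of finite almost simple groups by conjugates.
J. Algebra {\bf268} (2003), 519--571.

\bibitem{GT}
{\sc R. Guralnick, P. H. Tiep}, The non-coprime $k(GV)$ problem. J. Algebra {\bf293} (2005),
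185--242.

\bibitem{Ja}
{\sc G. D. James}, On the minimal dimensions of irreducible representations of symmetric
groups. Math. Proc. Cambridge Philos. Soc. {\bf94} (1983), 417--424.

\bibitem{Ke}
{\sc T. M. Keller}, Fixed conjugacy classes of normal subgroups and the $k(GV)$-problem.
J. Algebra {\bf305} (2006), 457--486.

\bibitem{KeM}
{\sc G. Kemper, G. Malle}, The finite irreducible linear groups with polynomial ring of
invariants. Transform. Groups {\bf2} (1997), 57--89.

\bibitem{KLLS}
{\sc R. Kessar, M. Linckelmann, J. Lynd, J. Semeraro}, Weight conjectures for fusion systems.
Adv. Math. {\bf357} (2019), 106825.

\bibitem{KM13}
{\sc R. Kessar, G. Malle}, Quasi-isolated blocks and Brauer's height zero conjecture. Ann. of
Math. {\bf178} (2013), 321--384.

\bibitem{KM15}
{\sc R. Kessar, G. Malle}, Lusztig induction and $\ell$-blocks of finite reductive groups.
Pacific J. Math. {\bf279} (2015), 269--298.

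\bibitem{KL}
{\sc P. Kleidman, M. Liebeck}, \emph{The Subgroup Structure of the Finite Classical Groups}.
Cambridge University Press, 1990.

\bibitem{Li}
{\sc M. Linckelmann}, \emph{The Block Theory of Finite Group Algebras I, II}. Cambridge
University Press, 2018.

\bibitem{Ma}
{\sc G. Malle}, On a minimal counterexample to Brauer's $k(B)$-conjecture. Israel J. Math.
{\bf228} (2018), 527--556.

\bibitem{MNR}
{\sc G. Malle, G. Navarro, G. R. Robinson}, Conjugacy class numbers and $\pi$-subgroups.
Pacific J. Math. {\bf311} (2021), 135--164.

\bibitem{Mo}
{\sc A. Moret\'o}, The main problem of block theory: picky elements and subnormalizers.
arXiv:2604.24565.

\bibitem{Mu}
{\sc M. Murai}, On blocks of normal subgroups of finite groups. Osaka J. Math. {\bf50} (2013),
1007--1020.

\bibitem{Na}
{\sc H. Nagao}, On a conjecture of Brauer for $p$-solvable groups. J. Math. Osaka City Univ.
{\bf13} (1962), 35--38.

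\bibitem{NT}
{\sc H. Nagao, Y. Tsushima}, \emph{Representations of Finite Groups}. Academic Press, 1989.

\bibitem{Ol84}
{\sc J. B. Olsson}, On the number of characters in blocks of finite general linear, unitary
and symmetric groups. Math. Z. {\bf186} (1984), 41--47.

\bibitem{Ol93}
{\sc J. B. Olsson}, \emph{Combinatorics and Representations of Finite Groups}. Universit\"at
Essen, 1993.

\bibitem{OAI}
{\sc OpenAI}, The blockwise Alperin weight conjecture. Preprint, September 2026,
github.com/openai/math.

\bibitem{Ro1}
{\sc G. R. Robinson}, On Brauer's $k(B)$-problem for blocks of $p$-solvable groups with
non-Abelian defect groups. J. Algebra {\bf280} (2004), 738--742.

\bibitem{Ro2}
{\sc G. R. Robinson}, Bounding numbers and heights of characters in $p$-constrained groups.
In: \emph{Finite Groups 2003}, de Gruyter, 2004, 307--317.

\bibitem{RT}
{\sc G. R. Robinson, J. G. Thompson}, On Brauer's $k(B)$-problem. J. Algebra {\bf184} (1996),
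1143--1160.

\bibitem{Sa}
{\sc B. Sambale}, \emph{Blocks of Finite Groups and Their Invariants}. Lecture Notes in Math.
2127, Springer, 2014.

\end{thebibliography}
\end{document}
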